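# Analytic Toeplitz operators with arbitrary bounded symbols: commutants, reducing subspaces, unitary equivalence and similarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the analytic Toeplitz operators $T_\phi$ on $H^2$ up to unitary equivalence and up to similarity, for all nonconstant $\phi\in H^\infty$. In the same generality we determine their reducing subspaces and double commutants, and we decide which are totally Abelian. The von Neumann algebra $\{T_\phi,T_\phi^*\}'$ is always the tensor product of a free group von Neumann algebra and a type I factor. The Cowen–Thomson commutant theorem is extended to all bounded symbols in VMOA, hence to the whole disk algebra.

## 1. Introduction

Throughout, $\phi,\psi\in H^\infty$ are nonconstant, $T_\phi f=\phi f$ on $H^2$, and $\zeta$ is the coordinate function. An *inner map* is a nonconstant inner function $u$. We put $K_u=H^2\ominus uH^2$ and $\deg u=\dim K_u\le\infty$. An operator is *totally Abelian* if its commutant is commutative.

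### Previous results

**Commutants.** The main general theorem is due to Thomson [T] and Cowen [C1], following [DW, BDU]. If the inner factor of some $\phi-\phi(a)$ is a finite Blaschke product, then $\phi=h\circ B$ and $\{T_\phi\}'=\{T_B\}'$ for a finite Blaschke product $B$. Dan, Guo and Huang [DGH] characterized total Abelianness geometrically for symbols meromorphic in $\mathbb C$, and described the case of general symbols as "beyond touch". Double commutants in the Cowen–Thomson class are studied in [GL]. Outside that class, the commutant need not lift to $L^2$ [C2].

**Reducing subspaces.** Nordgren [N] asked whether a reducible $T_\phi$ must have a symbol that is a function of an inner map of degree greater than one. Abrahamse [A] showed that the covering map of an annulus is a counterexample. Covering maps are treated further in [AB, AD, C1], and on the Bergman space in [GH], where group von Neumann algebras appear.

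**Equivalence and intertwining.** Cowen [C3] observed that $T_{f\circ u}$ is a direct sum of $\deg u$ copies of $T_f$. He obtained a converse under the finite Blaschke product hypothesis above; see also [HJ]. Deddens [D] and Bourdon–Shapiro [BS] decided whether $XT_\phi=T_\psi X$ has a nonzero solution for special classes of symbols, including univalent $\phi$ and certain covering maps.

### New results

Call a nonconstant $h\in H^\infty$ *primitive* if $h=f\circ u$, with $f\in H^\infty$ and $u$ an inner map, forces $u\in\operatorname{Aut}\mathbb D$. Every $\phi$ has a factorization
$$\phi=h\circ\theta,\qquad h\text{ primitive},\quad\theta\text{ an inner map},$$
unique up to an automorphism of $\mathbb D$. This is essentially due to Ball [Ba] and is proved in Section 2. We call $h$ the *core* of $\phi$ and put
$$d(\phi)=\deg\theta,\qquad \Gamma=\{\gamma\in\operatorname{Aut}\mathbb D:h\circ\gamma=h\}.$$
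The group $\Gamma$ is free, possibly trivial. Its group von Neumann algebra is denoted $L(\Gamma)$.

**Theorem A (classification).**

1. $T_\phi$ and $T_\psi$ are unitarily equivalent if and only if $\phi$ and $\psi$ have a common core and $d(\phi)=d(\psi)$. Equivalently, $\phi=f\circ u$ and $\psi=f\circ v$ with $f\in H^\infty$ and inner maps $u,v$ of equal degree.
2. They are similar if and only if $\phi$ and $\psi$ have a common core and either $d(\phi)=d(\psi)$ or $\Gamma\ne\{1\}$.

**Theorem B (reducing subspaces).**
$$\{T_\phi,T_\phi^*\}'\cong L(\Gamma)\,\bar\otimes\,B(K_\theta).$$
More precisely, $T_\phi\cong T_h\otimes I_{K_\theta}$, and $\{T_h,T_h^*\}'$ is generated by the unitaries $f\mapsto\sqrt{\gamma'}\,(f\circ\gamma)$, $\gamma\in\Gamma$.

In particular, $T_\phi$ is reducible if and only if $\phi$ is a function of an inner map of degree greater than one or is invariant under a nontrivial automorphism. So the mechanisms of Nordgren and Abrahamse are the only ones.

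A *$\phi$-pair* is a pair $(u,v)$ of holomorphic self-maps of $\mathbb D$ such that $u$ is an inner map and $\phi\circ u=\phi\circ v$. Function pairs of this kind were studied by Stephenson [S1].

**Theorem C (intertwiners and commutants).**

1. The equation $XT_\phi=T_\psi X$ has a nonzero bounded solution if and only if $\psi\circ u=\phi\circ v$ for an inner map $u$ and a holomorphic self-map $v$ of $\mathbb D$.
2. $\{T_\phi\}''=\{T_g: g\in H^\infty,\ g\circ u=g\circ v\text{ for every }\phi\text{-pair }(u,v)\}$.
3. $T_\phi$ is totally Abelian if and only if $u=v$ in every $\phi$-pair.
4. Every operator in $\{T_\phi\}'$ extends to an operator on $L^2(\mathbb T)$ commuting with multiplication by $\phi$ if and only if $v$ is inner in every $\phi$-pair.

Deddens and Wong [DW] asked whether $\{T_\phi\}'$ is always the commutant of an inner function. The last theorem says exactly when it is. Write $P$ for the Poisson integral, and let $\mathcal G_\phi=P[|\phi|^2]-|\phi|^2$ be the Garsia function.

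**Theorem D.**

1. $\{T_\phi\}'=\{T_\omega\}'$ for some inner map $\omega$ if and only if $\Gamma=\{1\}$ and $v$ is inner in every $\phi$-pair. In that case one can take $\omega=\theta$.
2. If $\limsup_{|a|\to1}\mathcal G_\phi(a)<\sup_{\mathbb D}\mathcal G_\phi$, then $\theta$ is a finite Blaschke product and $\{T_\phi\}'=\{T_\theta\}'$. This applies to every nonconstant $\phi\in H^\infty\cap\mathrm{VMOA}$, for which the limit is $0$.

Following Thomson and Cowen, we represent an intertwiner by a function on the curve $\psi(z)=\phi(w)$. The main new step is Proposition 3.2. It identifies the components of this curve that can carry an operator, with no assumption on valence or boundary regularity. Its proof uses boundary values, and we make no claim about the Bergman space.

## 2. The core of a symbol

Let $m$ be normalized Lebesgue measure on $\mathbb T$, and let $b_a=(\zeta-a)/(1-\bar a\zeta)$. We use Beurling's theorem, the nontangential maximal theorem and Privalov's uniqueness theorem (see [G]), along with three other classical facts.

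**(F1)** (Littlewood, Löwner, Ryff [Ry].) Let $v$ be a holomorphic self-map of $\mathbb D$. Then $C_vf=f\circ v$ is bounded on $H^2$ and takes outer functions to outer functions. Under the boundary function of $v$, null subsets of $\mathbb T$ have null preimages. For $f\in H^2$, the boundary function of $f\circ v$ is $f(v(\xi))$ a.e. If $v$ is an inner map, it carries $m$ to harmonic measure at $v(0)$.

**(F2)** (Frostman, Rudin [R].) Call $\lambda\in\mathbb C$ *good for $\phi$* if the inner factor of $\phi-\lambda$ is a possibly constant Blaschke product with simple zeros. Almost every $\lambda$, in the sense of area, is good. In particular, inner maps have dense range in $\mathbb D$.

**(F3)** (Wold decomposition.) For an inner map $u$, the map $f\otimes e\mapsto e\cdot(f\circ u)$ defines a unitary $H^2\otimes K_u\to H^2$. It carries $T_g\otimes I$ to $T_{g\circ u}$ for every $g\in H^\infty$.

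**Lemma 2.1.** Let $\theta$ be inner with $\theta(a)=0$. Suppose $\mathcal M\subset H^2$ and $(f-f(a))/\theta\in\mathcal M$ for all $f\in\mathcal M$. Then each $f\in\mathcal M$ equals $g\circ\theta$ with $g\in H^2$, and $g$ is bounded if $f$ is.

*Proof.* Composing with an automorphism, assume $a=0$. Iteration gives $f=\sum_{j<n}c_j\theta^j+\theta^nf_n$, with $\sum_{j<n}|c_j|^2+\|f_n\|^2=\|f\|^2$. Since $\theta^nf_n\to0$ pointwise in $\mathbb D$, we can take $g=\sum c_j\zeta^j$. The last assertion follows from (F1). ∎

**Proposition 2.2.** Every $\phi$ has a core. If $h_1\circ u=h_2\circ v$, with $h_1,h_2$ primitive and $u,v$ inner maps, then $v=\gamma\circ u$ and $h_1=h_2\circ\gamma$ for some $\gamma\in\operatorname{Aut}\mathbb D$.

*Proof.* Let $\Omega$ be the set of inner maps $\omega$ with $\phi\in H^\infty\circ\omega$. Put $\mathcal M=\bigcap_{\omega\in\Omega}H^2\circ\omega$ and $\mathcal M_0=\{f\in\mathcal M:f(0)=0\}$. Then $\phi-\phi(0)\in\mathcal M_0$. Let $\theta H^2$ be the closed shift-invariant subspace generated by $\mathcal M_0$, so that $\theta$ is inner and $\theta(0)=0$.

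Fix $\omega\in\Omega$. Write $\mathcal M_0=\mathcal L\circ\omega$, and let $\eta H^2$ be the invariant subspace generated by $\mathcal L$. The inner function $\eta\circ\omega$ divides every member of $\mathcal M_0$. It also belongs to $\theta H^2$, because $C_\omega$ is continuous. Adjusting a constant, we get $\theta=\eta\circ\omega$ and $\mathcal M_0/\theta\subset H^2\circ\omega$. This holds for every $\omega\in\Omega$, so Lemma 2.1 gives $\phi=h\circ\theta$ with $h\in H^\infty$.

If $h=f\circ\omega$ with $\omega$ an inner map, then $\omega\circ\theta\in\Omega$. Hence $\theta=\eta\circ\omega\circ\theta$ for an inner $\eta$, so $\eta\circ\omega$ is the identity. By the Schwarz–Pick lemma, $\omega$ is an automorphism. Thus $h$ is primitive.

Finally, suppose $\phi=f\circ\omega$ with $f$ primitive and $\omega$ an inner map. Then $\theta=\eta\circ\omega$ and $f=h\circ\eta$, so $\eta$ is an automorphism. Applying this to both factorizations of $h_1\circ u=h_2\circ v$ proves the second assertion. ∎

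The group $\Gamma$ is discrete because $h$ is nonconstant. It has no elliptic elements, since one of order $k\geq2$ fixing $a$ would make $h$ a function of $b_a^k$. So $\Gamma$ is the fundamental group of the noncompact Riemann surface $\mathbb D/\Gamma$, and is therefore free.

Every countable rank occurs, with every value of $d(\phi)$. Indeed, let $h$ be the covering map of a bounded domain $D$ that is the interior of its closure. Suppose $h=f\circ\omega$ with $\omega$ an inner map. Since $\omega$ has dense range, $f(\mathbb D)\subset D$, so $f$ lifts to give $f=h\circ\eta$. Then $\eta\circ\omega$ is a deck transformation, and $\omega$ is an automorphism. Thus $h$ is primitive and $\Gamma\cong\pi_1(D)$.

**Lemma 2.3.** Let $h$ be primitive, with group $\Gamma$.

(a) Let $\Lambda\ne\{1\}$ be a subgroup of $\Gamma$, and let $b$ be the Blaschke product with simple zeros on an orbit $\Lambda a$. Then $b\circ\gamma=\chi(\gamma)b$ for a nontrivial character $\chi$ of $\Lambda$.

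(b) If $\gamma\in\Gamma\setminus\{1\}$, there is a holomorphic $g$ on $\mathbb D$ with bounded real part such that $g\circ\gamma=g+2\pi i$.

*Proof.* (a) The orbit lies in the zero set of $h-h(a)$, so $b$ exists. Each $b\circ\gamma$ is a Blaschke product with the same zeros, which defines $\chi$. If $\chi$ were trivial, Lemma 2.1 would apply to the $\Lambda$-invariant functions in $H^2$. It would make $h$ a function of $b$, contradicting primitivity.

(b) Let $\Sigma$ be the $\sigma$-algebra of $\gamma$-invariant measurable subsets of $\mathbb T$. For real $k\in L^\infty(\Sigma)$, a holomorphic $g$ with real part $P[k]$ satisfies $g\circ\gamma=g+ic$ with $c\in\mathbb R$. If $c\ne0$ for some $k$, rescale $g$.

Otherwise $L^2(\Sigma)$ is invariant under the Riesz projection, and we argue as in [Ba, Al]. The conditional expectation $\mathbb E$ onto $L^2(\Sigma)$ commutes with that projection, so $\mathbb E\zeta^n\in\zeta H^\infty$ for $n\ge1$. Put $\mathcal M=H^2\cap L^2(\Sigma)$ and $\mathcal M_0=\mathcal M\cap\zeta H^2$; the latter contains $h-h(0)$.

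Let $l$ be the least order of vanishing at $0$ in $\mathcal M_0$. Choose a unit vector $\omega\in\mathcal M_0$ orthogonal to $\mathcal M_0\cap\zeta^{l+1}H^2$. For $f\in\mathcal M_0$ and $n\ge1$,
$$\int\zeta^nf\bar\omega\,dm=\int(\mathbb E\zeta^n)f\bar\omega\,dm=0.$$
Taking $f=\omega$ shows that $\omega$ is inner. The identity then gives $\mathcal M_0/\omega\subset\mathcal M$. By Lemma 2.1, $h$ is a function of $\omega$. But $\omega\circ\gamma=\omega$, so $\omega$ is not an automorphism. This contradicts primitivity. ∎

## 3. Intertwiners

Put
$$\mathcal I(\phi,\psi)=\{X\in B(H^2):XT_\phi=T_\psi X\},\qquad V=\{(z,w)\in\mathbb D^2:\psi(z)=\phi(w)\}.$$
The analytic curve $V$ has countably many irreducible components. The normalization of a component $W$ carries nonconstant bounded holomorphic functions, so its universal cover is $\mathbb D$. This gives a surjective *uniformization* $(u,v):\mathbb D\to W$, with $u$ and $v$ nonconstant. Call $W$ *admissible* if $u$ is inner, and *bi-inner* if both $u$ and $v$ are inner.

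Any nonconstant holomorphic $(u_1,v_1):\mathbb D\to V$ factors as $(u,v)\circ\omega$ through the uniformization of a component. If $u_1$ is inner, then so are $\omega$ and $u$, by (F1). Consequently, when $\psi=\phi$,
$$v\text{ is inner in every }\phi\text{-pair}\iff\text{every admissible component is bi-inner}.\tag{1}$$

For $w\in\mathbb D$, let $Q_w\phi=(\phi-\phi(w))/(\zeta-w)\in H^\infty$. Define the *density* of $X\in\mathcal I(\phi,\psi)$ by
$$\sigma_X(z,w)=(XQ_w\phi)(z),\qquad(z,w)\in V.$$
It is holomorphic on $V$, and each of its values is weak-operator continuous in $X$. The *support* of $X$ is the set of components on which $\sigma_X\not\equiv0$.

**Lemma 3.1.** Let $X\in\mathcal I(\phi,\psi)$.

(a) For $g\in H^\infty$, we have $\sigma_{T_gX}=g(z)\sigma_X$ and $\sigma_{XT_g}=g(w)\sigma_X$.

(b) Suppose $\lambda=\psi(z)$ is good for $\phi$. List the points of $\phi^{-1}(\lambda)$ as $w_1,w_2,\dots$, and let $B_n$ be the normalized Blaschke product with zeros $w_j$, $j>n$. Then, for all $f\in H^2$,
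$$(Xf)(z)=\lim_{n\to\infty}\sum_{j\le n}B_n(w_j)\,\frac{\sigma_X(z,w_j)}{\phi'(w_j)}\,f(w_j).\tag{2}$$
In particular, $\sigma_X$ determines $X$.

*Proof.* The functional $f\mapsto(Xf)(z)$ annihilates $(\phi-\psi(z))H^2$. The first identity in (a) is immediate. The second follows from $(g-g(w))Q_w\phi=(\phi-\phi(w))Q_wg$.

In (b), the closure of $(\phi-\lambda)H^2$ consists of all functions in $H^2$ that vanish at every $w_j$. One such function is
$$B_nf-\sum_{j\le n}\frac{B_n(w_j)f(w_j)}{\phi'(w_j)}\,Q_{w_j}\phi.$$
Since $B_nf\to f$ in $H^2$, formula (2) follows. It applies to almost every $z$, so it determines $X$. ∎

**Proposition 3.2.** Every component in the support of an intertwiner is admissible.

*Proof.* Put $p_n=\overline{\zeta\,X^*(\zeta^n)}\in L^2(\mathbb T)$ and $p^z=\sum_{n\ge0}z^np_n$. Then $\|p_n\|\le\|X\|$ and
$$(Xf)(z)=\int f\,p^z\,\zeta\,dm.$$
Let $G^z=(\phi-\psi(z))p^z$. The intertwining relation gives $\int fG^z\zeta\,dm=0$ for all $f\in H^2$, so $G^z\in H^2$. As $G^z$ is holomorphic in $z$, we can write $G^z=\sum z^nG_n$, where $G_n\in H^2$ and $\sum r^n\|G_n\|<\infty$ for every $r<1$. By Cauchy's formula, for $(z,w)\in V$,
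$$\sigma_X(z,w)=\int\frac{G^z\,\zeta}{\zeta-w}\,dm=\sum_nz^nG_n(w).\tag{3}$$

Outside a null set $N\subset\mathbb T$, we have $\sum r^n|p_n|<\infty$ for all $r<1$, and the countably many coefficient identities defining the $G_n$ hold pointwise. Hence
$$\sum_nz^nG_n(\eta)=(\phi(\eta)-\psi(z))\sum_nz^np_n(\eta)\qquad(\eta\in\mathbb T\setminus N,\ z\in\mathbb D).\tag{4}$$

Let $(u,v)$ uniformize a component $W$, and suppose that $A=\{\xi\in\mathbb T:|u(\xi)|<1\}$ has positive measure. We must show that $s=\sigma_X(u,v)$ vanishes identically.

First, $|v|=1$ a.e. on $A$. Otherwise $(u,v)(r\xi)$ would converge to a point of $\mathbb D^2$ as $r\to1$, for some $\xi\in\mathbb T$. The normalization map is proper with finite fibres, so the corresponding path in the normalization would converge. Its lift $r\mapsto r\xi$ to the universal cover would then converge in $\mathbb D$, which is absurd.

Next, let $M_n$ be the nontangential maximal function of $G_n\circ v$, for any fixed aperture. By (F1) and the maximal theorem, $\|M_n\|_2\le C\|G_n\|$. So for almost every $\xi$ we have $\sum r^nM_n(\xi)<\infty$ for all $r<1$. By (3), $s=\sum u^n\,(G_n\circ v)$. Dominated convergence now shows that, at almost every $\xi\in A$, the function $s$ has nontangential limit
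$$\sum_nu(\xi)^nG_n(v(\xi)).$$
By (F1), for almost every $\xi\in A$ we also have $v(\xi)\in\mathbb T\setminus N$ and $\phi(v(\xi))=\psi(u(\xi))$. Thus the limit is $0$, by (4). Privalov's theorem gives $s\equiv0$. ∎

For the converse, suppose $\psi\circ u=\phi\circ v$ with $u$ an inner map. For $e\in K_u$, define
$$J_ef=e\cdot(f\circ u),\qquad X_e=J_e^*C_v.$$

**Proposition 3.3.** The operators $X_e$ belong to $\mathcal I(\phi,\psi)$ and are not all zero. For $g\in H^\infty$, they all commute with $T_g$ if and only if $g\circ u=g\circ v$. If $(u,v)$ uniformizes $W$, every nonzero $X_e$ has support $\{W\}$.

*Proof.* By (F3), $J_e^*T_{g\circ u}=T_gJ_e^*$ and $\bigcap_e\ker J_e^*=\{0\}$. So some $X_e1$ is nonzero, and
$$X_eT_{g_1}-T_{g_2}X_e=J_e^*\,T_{g_1\circ v-g_2\circ u}\,C_v .$$
Applying the right side to $1$ shows that it vanishes for all $e$ exactly when $g_1\circ v=g_2\circ u$. This proves the first two assertions.

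Let $W'\ne W$ be another component. Almost every $(z,w)\in W'$ lies outside $W$ and has $z$ good for $u$. For such a point, $u(t)=z$ implies $\phi(v(t))=\phi(w)$ and $v(t)\ne w$. So $(Q_w\phi)\circ v$ vanishes on $u^{-1}(z)$. Formula (2) for $J_e^*\in\mathcal I(u,\zeta)$ gives $\sigma_{X_e}(z,w)=0$. ∎

Write $M_\phi$ for multiplication by $\phi$ on $L^2(\mathbb T)$. We say that $X\in\mathcal I(\phi,\psi)$ *lifts* if it has a bounded extension $\tilde X$ to $L^2$ with $\tilde XM_\phi=M_\psi\tilde X$.

**Proposition 3.4.** $X$ lifts if and only if every component in its support is bi-inner. In that case it has a lift of the same norm.

*Proof.* Suppose $X$ lifts. For the bilinear form $[f,g]=\int fg\zeta\,dm$ on $L^2$, the space $H^2$ is its own annihilator. So the transpose of $\tilde X$ preserves $H^2$ and restricts to some $Y\in\mathcal I(\psi,\phi)$. If $\psi(z)=\phi(w)=\lambda$, then
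$$\sigma_X(z,w)=\Big[\tilde X\frac{\phi-\lambda}{\zeta-w},\frac1{\zeta-z}\Big]=\Big[\tilde X\frac1{\zeta-w},Q_z\psi\Big]=\sigma_Y(w,z).$$
Proposition 3.2, applied to $X$ and to $Y$, shows that every component in the support is bi-inner.

Conversely, let $X\ne0$ have bi-inner support. Choose $\lambda\in\phi(\mathbb D)\cap\psi(\mathbb D)$, and let $B$ and $C$ be the inner factors of $\phi-\lambda$ and $\psi-\lambda$. Every $Y\in\mathcal I(\phi,\psi)$ maps $BH^2$ into $CH^2$. So $\alpha(Y)=T_C^*YT_B$ satisfies $T_C\alpha(Y)=YT_B$, and $\alpha$ is a contraction of $\mathcal I(\phi,\psi)$ into itself.

On a bi-inner component $W$, both $B\circ v$ and $C\circ u$ are inner factors of the same function. Hence $B(w)=\chi_WC(z)$ on $W$, for a unimodular constant $\chi_W$. By Lemma 3.1(a), $\alpha^n(X)$ has the same support as $X$, with density $\chi_W^n\sigma_X$ on $W$.

By compactness of a countable product of circles, there are $n_k\to\infty$ with $\chi_W^{n_k}\to1$ for every $W$ in the support. For $j\ge0$, let $Y_j$ be a weak-operator cluster point of $\alpha^{n_k-j}(X)$. Its density on $W$ is $\chi_W^{-j}\sigma_X$. Therefore
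$$Y_0=X,\qquad Y_{j+1}T_B=T_CY_j,\qquad\|Y_j\|\le\|X\|.$$
The formula $\tilde X(\bar B^jf)=\bar C^jY_jf$ is thus consistent. It defines the required lift on the dense subspace $\bigcup_j\bar B^jH^2$ of $L^2$. ∎

**Proof of Theorem C.** Part 1 follows from Lemma 3.1(b) and Propositions 3.2 and 3.3.

For part 2, a member of $\{T_\phi\}''$ commutes with $T_\zeta$, so it is some $T_g$ with $g\in H^\infty$. Proposition 3.3 gives $g\circ u=g\circ v$ for every $\phi$-pair. Conversely, let $g$ satisfy this condition and let $X\in\{T_\phi\}'$. The density of $XT_g-T_gX$ is $(g(w)-g(z))\sigma_X$, which vanishes by Proposition 3.2. Hence $XT_g=T_gX$.

For part 3, $\{T_\phi\}'$ is commutative exactly when $T_\zeta\in\{T_\phi\}''$, so part 2 applies. Part 4 follows from (1) and Propositions 3.2–3.4. ∎

## 4. Proof of Theorem B

By (F3), $T_\phi\cong T_h\otimes I_{K_\theta}$. So it suffices to determine $\mathcal N=\{T_h,T_h^*\}'$. We use Section 3 with both symbols equal to $h$. By Proposition 2.2, the bi-inner components are exactly the graphs $\{(z,\gamma z)\}$ with $\gamma\in\Gamma$.

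The operator $M_h$ is the minimal normal extension of $T_h$. Indeed, the closed span of the spaces $\bar h^nH^2$ is $\zeta$-invariant and contains $H^2$. It is therefore $L^2$ or $qH^2$ with $|q|=1$, and the second case would force $\bar h\in H^\infty$.

By uniqueness of minimal normal extensions, every unitary in $\mathcal N$ lifts. The unitaries span $\mathcal N$. By Proposition 3.4, we may thus regard the support of any $X\in\mathcal N$ as a subset of $\Gamma$.

For $X\in\{T_h\}'$, define the meromorphic function
$$\delta_X(z)=\sigma_X(z,z)/h'(z).$$
Note that $\delta_I=1$.

**Step 1. If $X\in\mathcal N$ and $0\le X\le I$, then $\delta_X$ is a constant in $[0,1]$.**

For $S\subset\Gamma$, let
$$\mathcal C_S=\{Y\in\mathcal N:0\le Y\le I,\ \delta_Y=\delta_X,\ \operatorname{supp}Y\subset S\}.$$
These sets are convex and weak-operator compact, and $X\in\mathcal C_\Gamma$. By compactness and Zorn's lemma, there is a minimal $S$ with $\mathcal C_S\ne\emptyset$.

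Suppose the group $\Lambda$ generated by $S$ is nontrivial. Choose $a$ with $h(a)$ good for $h$, and take $b$ and $\chi$ from Lemma 2.3(a). Let $Y\in\mathcal C_S$. If $z\in\Lambda a$ and $\sigma_Y(z,w)\ne0$, then $w\in\Lambda a$. Formula (2) therefore shows that $Y(bH^2)\subset bH^2$.

It follows that $\beta(Y)=T_b^*YT_b$ satisfies $T_b\beta(Y)=YT_b$ and commutes with $T_h$. Also $0\le\beta(Y)\le I$, so $\beta(Y)\in\mathcal N$. By Lemma 3.1(a), its density on the graph of $\gamma\in S$ is $\chi(\gamma)\sigma_Y$, and its density vanishes on the other components. So $\beta$ maps $\mathcal C_S$ into itself.

Any cluster point of the averages $n^{-1}\sum_{j<n}\beta^j(Y)$ lies in $\mathcal C_{S\cap\ker\chi}$. Since $\chi$ is nontrivial on $\Lambda$, this contradicts the minimality of $S$.

Hence $S\subset\{1\}$. By Lemma 3.1, any $Y\in\mathcal C_S$ commutes with $T_\zeta$. Being self-adjoint, it is a scalar in $[0,1]$, and this scalar equals $\delta_X$.

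Thus $\tau(X)=\delta_X$ defines a weak-operator continuous state on $\mathcal N$.

**Step 2. The state $\tau$ determines the algebra.**

Since $\Gamma$ is free, square roots can be chosen so that
$$U_\gamma f=\sqrt{(\gamma^{-1})'}\,(f\circ\gamma^{-1})$$
is a unitary representation of $\Gamma$ in $\mathcal N$. For $\gamma\ne1$ we have $(Q_zh)(\gamma^{-1}z)=0$, so $\tau(U_\gamma)=0$.

Write $U=U_{\gamma^{-1}}$ as $Uf=j\cdot(f\circ\gamma)$, where $j^2=\gamma'$. The Möbius identity $\gamma(\zeta)-\gamma(z)=j(\zeta)j(z)(\zeta-z)$ gives $UQ_{\gamma z}h=Q_zh/j(z)$. Also $h'(z)=h'(\gamma z)j(z)^2$. Evaluating $\delta_{UX}$ at $z$ and $\delta_{XU}$ at $\gamma z$, we get
$$\tau(UX)=\frac{j(z)\,\sigma_X(\gamma z,z)}{h'(z)}=\tau(XU)\qquad(X\in\mathcal N).\tag{5}$$
As $X$ is supported on graphs, (5) and Lemma 3.1(b) give
$$\tau(U_\gamma X)=0\text{ for all }\gamma\in\Gamma\quad\Longrightarrow\quad X=0.\tag{6}$$
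By (6) and the Cauchy–Schwarz inequality, $\tau$ is faithful.

Let $\mathcal N_0=\{U_\gamma:\gamma\in\Gamma\}''$. By (5) and continuity, $\tau(YX)=\tau(XY)$ for $Y\in\mathcal N_0$ and $X\in\mathcal N$. So $\tau$ is a faithful normal trace on $\mathcal N_0$. For positive $X\in\mathcal N$ and positive $Y\in\mathcal N_0$,
$$0\le\tau(YX)=\tau(Y^{1/2}XY^{1/2})\le\|X\|\,\tau(Y).$$
The Radon–Nikodym theorem for a finite trace gives $X_0\in\mathcal N_0$ with $\tau(YX)=\tau(YX_0)$ for all $Y\in\mathcal N_0$. By (6), $X=X_0$. Thus $\mathcal N=\mathcal N_0$.

In the GNS space of $\tau$, the $U_\gamma$ form an orthonormal basis on which $\Gamma$ acts by left translation. Hence $\mathcal N\cong L(\Gamma)$. ∎

## 5. Proof of Theorem A

**Lemma 5.1.** Let $X\in\mathcal I(\phi,\psi)$ and $Y\in\mathcal I(\psi,\phi)$. Suppose $\phi(a)$ is good for $\psi$ and $\sigma_{YX}(a,a)\ne0$. Then some bi-inner component contains a point $(z,a)$ with $\sigma_X(z,a)\ne0$.

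*Proof.* Apply (2) to $Y$ and $f=XQ_a\phi$ at the point $a$. Some term is nonzero, so $\sigma_Y(a,z)\sigma_X(z,a)\ne0$ for some $z$ with $\psi(z)=\phi(a)$. Any component through $(z,a)$ lies in the support of $X$, and its image under exchange of coordinates lies in the support of $Y$. By Proposition 3.2 it is bi-inner. ∎

Suppose $X\in\mathcal I(\phi,\psi)$ is invertible. Choose $a$ with $\phi'(a)\ne0$ and $\phi(a)$ good for $\psi$. Lemma 5.1 with $Y=X^{-1}$ gives inner maps $u,v$ with $\psi\circ u=\phi\circ v$. By Proposition 2.2, $\phi$ and $\psi$ have a common core $h$.

Write $T^{(d)}$ for the direct sum of $d$ copies of $T$. By (F3), it remains to compare $T_h^{(d)}$ and $T_h^{(d')}$ for $1\le d,d'\le\infty$.

**Unitary equivalence forces $d=d'$.** A unitary equivalence has matrix entries $X_{ij}\in\mathcal N$. Since $\tau$ is a normal trace,
$$d=\sum_{i,j}\tau(X_{ij}^*X_{ij})=\sum_{i,j}\tau(X_{ij}X_{ij}^*)=d'.$$
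Together with (F3), this proves part 1.

**If $\Gamma=\{1\}$, similarity forces $d=d'$.** Fix $a$ with $h(a)$ good for $h$, and put $\varepsilon(X)=\delta_X(a)$ for $X\in\{T_h\}'$. The only bi-inner component is the diagonal. So Lemma 5.1 shows that $\varepsilon(X)=0$ implies $\varepsilon(YX)=0$ for all $Y\in\{T_h\}'$. Since $\varepsilon$ is linear and unital, it is multiplicative.

Suppose $d<d'$, so that $d$ is finite. A similarity and its inverse have entries $X_{ij},Y_{jk}\in\{T_h\}'$ with
$$\sum_{j=1}^dX_{ij}Y_{jk}=\delta_{ik}I\qquad(1\le i,k\le d+1).$$
Applying $\varepsilon$ factors the identity of $\mathbb C^{d+1}$ through $\mathbb C^d$, which is impossible.

**If $\Gamma\ne\{1\}$, all the $T_h^{(d)}$ are similar.** Take $\gamma$ and $g$ as in Lemma 2.3(b). Put $U=U_{\gamma^{-1}}$ and $S_t=T_{\exp(tg)}$ for $t\in\mathbb R$. The $S_t$ form a strongly continuous group, and
$$US_t=e^{2\pi it}S_tU.$$
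Write $U=\int_{[0,1)}e^{2\pi ix}\,dE(x)$. The relation above gives
$$S_tE(\Delta)=E(\Delta+t\bmod1)S_t.\tag{7}$$
In particular $E$ has no atoms, since one eigenvalue of $U$ would produce uncountably many.

Define
$$R_t=\sum_{k\in\mathbb Z}S_{t-k}\,E\big(\{x\in[0,1):\lfloor x+t\rfloor=k\}\big).$$
At most two terms are nonzero, and they have $|t-k|<1$. So the $R_t$ are uniformly bounded. They are strongly continuous because $E$ has no atoms. Clearly $R_0=I$ and $R_{t+1}=R_t$. From (7) and the identity $\lfloor(x+t-k)+s\rfloor=\lfloor x+s+t\rfloor-k$, we get $R_sR_t=R_{s+t}$. Moreover, $R_t$ commutes with $T_h$, and $UR_t=e^{2\pi it}R_tU$.

Give $H^2$ the equivalent inner product $\int_0^1\langle R_tf_1,R_tf_2\rangle\,dt$. For this inner product, $U$ and all the $R_t$ are unitary. Hence $H^2$ is the orthogonal sum of the spaces
$$H_n=\{f:R_tf=e^{2\pi int}f\text{ for all }t\},\qquad n\in\mathbb Z.$$
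The operator $T_h$ preserves each $H_n$. The unitary $U$ maps $H_n$ onto $H_{n-1}$ and commutes with $T_h$. So $T_h$ is similar to $(T_h|_{H_0})^{(\infty)}$, and therefore so is every $T_h^{(d)}$. This proves part 2. ∎

## 6. Proof of Theorem D

**Part 1.** Suppose $\Gamma=\{1\}$ and $v$ is inner in every $\phi$-pair. Proposition 2.2 gives $\theta\circ u=\theta\circ v$ for each such pair. So $\phi$ and $\theta$ have the same pairs. By Theorem C(2), $T_\phi$ and $T_\theta$ have the same double commutant, hence the same commutant.

Conversely, suppose $\{T_\phi\}'=\{T_\omega\}'$ with $\omega$ an inner map. By Theorem C(2), each $\phi$-pair satisfies $\omega\circ v=\omega\circ u$. This function is inner, so $v$ is inner. Also $\{T_\phi,T_\phi^*\}'=\{T_\omega,T_\omega^*\}'\cong B(K_\omega)$ has minimal projections. When $\Gamma$ is infinite, $L(\Gamma)\bar\otimes B(K_\theta)$ has none. Theorem B therefore gives $\Gamma=\{1\}$.

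**Part 2.** Let $f\in H^\infty$ be nonconstant, so that $\mathcal G_f>0$ in $\mathbb D$. For a holomorphic self-map $v$, the function
$$\mathcal G_f\circ v-\mathcal G_{f\circ v}=P[|f|^2]\circ v-P[|f\circ v|^2]$$
is bounded and harmonic. Since $P[|f|^2]$ is the real part of an $H^2$ function, (F1) gives the boundary values. They are $\mathcal G_f(v(\xi))$ where $|v(\xi)|<1$, and $0$ elsewhere. Hence
$$\mathcal G_{f\circ v}=\mathcal G_f\circ v\ \text{ if }v\text{ is an inner map},\qquad\mathcal G_{f\circ v}<\mathcal G_f\circ v\ \text{ everywhere otherwise}.\tag{8}$$

Choose $c$ strictly between the two quantities in the hypothesis. The set $O=\{\mathcal G_h>c\}$ is open and $\Gamma$-invariant. By (8), $\theta^{-1}(O)=\{\mathcal G_\phi>c\}$, which is nonempty and relatively compact in $\mathbb D$.

If $p\in O$ is good for $\theta$, then $b_p\circ\theta$ is a Blaschke product with finitely many zeros. So $\theta$ is a finite Blaschke product. It follows that $O=\theta(\theta^{-1}O)$ is relatively compact. Thus $\Gamma$ is finite, and hence trivial.

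Now let $(u,v)$ uniformize an admissible component $W$ of $\{\phi(z)=\phi(w)\}$. By (8),
$$\mathcal G_\phi\circ u\le\mathcal G_\phi\circ v,$$
with strict inequality everywhere unless $v$ is inner. The function $\mathcal G_\phi$ attains its maximum at some $a\in\mathbb D$. Choose $t_n$ with $u(t_n)\to a$. Eventually $\mathcal G_\phi(v(t_n))>c$, so a subsequence of $v(t_n)$ converges to some $a'\in\mathbb D$.

Since $W$ is closed in $\mathbb D^2$, we have $(a,a')=(u(t),v(t))$ for some $t$. The inequality cannot be strict at $t$, so $v$ is inner. Now apply (1) and part 1. ∎

## 7. Winding numbers do not detect total Abelianness

A question from [BDU, T] asks whether, for $\phi$ holomorphic on $\overline{\mathbb D}$, the least positive winding number of $\phi|_{\mathbb T}$ equals $d(\phi)$. It is answered affirmatively in [DGH] for symbols meromorphic in $\mathbb C$. The following example shows that it fails in general, so Theorem C(3) cannot be replaced by that criterion. Related valence questions are treated in [S2], and we claim no priority for the example.

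Let $F_\epsilon(z)=(z^2+\tfrac12)^2+\epsilon z$, with $\epsilon>0$ small. Since $F_0'\ne0$ on $\mathbb T$, the implicit function theorem gives a holomorphic $\kappa$ near $\mathbb T$, close to the identity, with $F_\epsilon\circ\kappa=F_0$. Let $\rho$ map $\mathbb D$ conformally onto the interior of the analytic Jordan curve $\kappa(\mathbb T)$. Then $\phi=F_\epsilon\circ\rho$ is holomorphic on $\overline{\mathbb D}$.

The curve $\phi|_{\mathbb T}$ is an orientation-preserving reparametrization of $F_0|_{\mathbb T}$. So all its winding numbers are even, and its winding number about $1$ is $2$. In particular $d(\phi)\le2$.

The function $\phi$ has three critical points in $\mathbb D$. Their critical values are $\tfrac14+O(\epsilon^2)$ and $\pm i\epsilon/\sqrt2+O(\epsilon^2)$, which are distinct. If $d(\phi)=2$, then $\phi$ is invariant under a nontrivial involution of $\mathbb D$. That involution would have to fix all three critical points, which is impossible. So $d(\phi)=1$, and $T_\phi$ is totally Abelian by Theorem D, although its least positive winding number is $2$.
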